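# Sharp lower bounds for the pollution effect in Galerkin discretisations of the Helmholtz equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** On general meshes, the known conditions for accuracy of the Helmholtz finite element method are only sufficient. We prove that they are necessary.

- On every quasi-uniform simplicial mesh, every Helmholtz solution incurs the pollution error $k(kh)^{2p}$.
- For smooth scatterers with arbitrary trapping, the known bounds on the relative error and the quasi-optimality constant are attained.
- On arbitrary meshes, accuracy with $O(k^d)$ unknowns forces $p\gtrsim\log k$.
- Any accurate Galerkin space whose basis functions extend over $\ell$ wavelengths needs $\gtrsim k^d\ell^{-d}(\log k/\log\log k)^{d-1}$ basis functions. A multilevel construction attains this bound.

## 1. Introduction

Let $d\in\{2,3\}$ and $k\ge1$. We write
$$P=-k^{-2}\Delta-1,\qquad a_0(u,v)=\int k^{-2}\nabla u\cdot\nabla\bar v-u\bar v,\qquad e_\theta(x)=e^{ik\theta\cdot x}\quad(|\theta|=1),$$
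and use the weighted norms
$$|v|_{m,U}^2=\sum_{|\alpha|=m}\|(k^{-1}\partial)^\alpha v\|_{L^2(U)}^2,\qquad \|v\|_{m,U}^2=\sum_{j\le m}|v|_{j,U}^2 .$$
We omit $U$ when it is the whole domain of $v$. Let $\rho=\rho(k)$ be the $L^2\to L^2$ norm of the solution operator of the problem under study. Then $\rho\asymp k$ for nontrapping problems, and $\rho$ can be exponentially large under trapping.

How quickly must a discretisation be refined, as $k\to\infty$, to maintain accuracy?

**Known sufficient conditions.** For finite elements of fixed degree $p$ and meshwidth $h$, if $\rho(kh)^{2p}$ is small, then
$$\frac{\|u-u_h\|_1}{\min_{v_h}\|u-v_h\|_1}\le C\big(1+\rho(kh)^p\big),\qquad \frac{\|u-u_h\|_1}{\|u\|_1}\le C\big((kh)^p+\rho(kh)^{2p}\big),\tag{1.1}$$
where the second bound is for $k$-oscillatory data. This was proved by Galkowski and Spence [GS1], following [IB, MS, DW, CN]. Chaumont-Frelet and Spence [CS] showed that approximating the geometry to order $q$ adds at most $C\rho h^q$ to the relative error.

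Two ways of reaching $O(k^d)$ unknowns are the following.

- One can take $p\asymp\log k$. This is due to Melenk and Sauter [MS]; see [GMS] for the most general version.
- One can use multiscale basis functions extending over $\log k$ wavelengths [Pe]. In [FHP], $(\log k)^{(d-1)/d}$ wavelengths are observed to suffice. Both are Petrov–Galerkin methods.

**Known necessary conditions.** For finite elements these rest on translation invariance. They cover uniform meshes in one dimension [IB], tensor-product grids [Ai], and fixed stencils on a uniform planar grid, the last being the theorem of Babuška and Sauter [BS]. The survey [GS2] describes (1.1) as "observed empirically to be optimal".

On general meshes there are lower bounds for the best approximation error [LXX, Ga], but these do not contain the factor $\rho$. The first proof of pollution in the presence of a scatterer, by Galkowski, Rachh and Spence [GRS], concerns second-kind boundary integral equations.

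To my knowledge, the theorems below are the first to show that (1.1) is sharp on unstructured meshes, that $p\gtrsim\log k$ is necessary on them, and that pollution affects all Galerkin spaces with local bases.

## 2. Results

An *$(h,\sigma)$-simplex* is a straight simplex of diameter at most $h$ that contains a ball of radius $\sigma h$.

### 2.1 Every solution is polluted

**Theorem 1.** *Fix $p\ge1$, $\sigma>0$ and bounded open sets $D'\Subset D$. There is $c>0$ such that the following holds whenever $kh\le c$. Let $X$ be the space of continuous piecewise polynomials of degree $\le p$ on a conforming mesh of $(h,\sigma)$-simplices covering $D$. Let $u\in H^1(D)$ and $u_h\in X$ satisfy*
$$Pu=0\ \text{ in }D,\qquad a_0(u_h,v_h)=0\ \text{ for all }v_h\in X\text{ supported in }D .$$
*Then*
$$\|u-u_h\|_{1,D}\ \ge\ c\,\min\{1,\ (kh)^p+k(kh)^{2p}\}\,\|u\|_{1,D'} .$$

Nothing is assumed outside $D$. No choice of boundary treatment, perfectly matched layer (PML) or geometric approximation can therefore remove this error.

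**Corollary.** *Let $u$ be the total field for the scattering of $e_\theta$ by any scatterer contained in $\{|x|\le R_0\}$. Let $D'=\{R_1<|x|<R_2\}\Subset D\subset\{|x|>R_0\}$, and let $u_h$ be as in Theorem 1. Then*
$$\|u-u_h\|_{1,D}\ge c\min\{1,(kh)^p+k(kh)^{2p}\}.$$

The comparison of geometric and pollution errors in [CS] is between two upper bounds. For nontrapping problems, the corollary shows that the pollution term in that comparison is really present.

### 2.2 Trapping

The remaining results use the following setting. Let $\Omega$ be a bounded Lipschitz domain, and let $\mathcal H$ be a closed subspace with $H^1_0(\Omega)\subset\mathcal H\subset H^1(\Omega)$. Let $a=a_k$ be a sesquilinear form on $\mathcal H$. We assume that there are a constant $M$ and a ball $B$, both independent of $k$, such that the concentric double $2B$ lies in $\Omega$ and:

**(H1)** $|a(u,v)|\le M\|u\|_1\|v\|_1$ and $\operatorname{Re}a(v,v)\ge M^{-1}\|v\|_1^2-M\|v\|_0^2$.

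**(H2)** $a(u,v)=a_0(u,v)$ whenever $u$ or $v$ belongs to $C_c^\infty(2B)$.

This allows rough coefficients, and truncation by a PML, an impedance condition or the Dirichlet-to-Neumann map.

We consider only those $k$ for which the problem is uniquely solvable. Define $\mathcal R$ and its $L^2$ adjoint $\mathcal R^*$ by
$$a(\mathcal Rf,v)=(f,v),\qquad a(v,\mathcal R^*g)=(v,g)\qquad(v\in\mathcal H),$$
and put $\rho=\|\mathcal R\|_{L^2\to L^2}$. For a finite-dimensional $V\subset\mathcal H$, a *Galerkin approximation* of $u$ is any $u_V\in V$ with $a(u-u_V,v)=0$ for all $v\in V$. We write $\operatorname{dist}(u,V)=\min_{v\in V}\|u-v\|_1$.

For Theorem 2 only, we specialise to the piecewise smooth setting of [CS].

**(S)** $\Omega$ is partitioned into finitely many smooth domains $Q\in\mathcal Q$. The space $\mathcal H$ imposes a Dirichlet condition on some components of $\partial\Omega$, and
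$$a(u,v)=\int_\Omega k^{-2}A\nabla u\cdot\nabla\bar v-\mu u\bar v .$$
Here $A=A^T$ and $\mu$ are independent of $k$ and smooth on each $\overline Q$, with $\operatorname{Re}A\ge c>0$ and $|\mu|\ge c>0$. The traces of $A$ on the interfaces and on the Neumann boundary are real.

Write $\|\cdot\|_{m,\mathcal Q}$ for the broken norms. For fixed $p,\sigma,C_0$, we consider spaces $V$ with two properties.

**(M1)** $\operatorname{dist}(v,V)\le C_0(kh)^p\|v\|_{p+1,\mathcal Q}$ for all piecewise $H^{p+1}$ functions $v\in\mathcal H$.

**(M2)** Each $\overline Q$ contains a family of $(h,\sigma)$-simplices with disjoint interiors that covers all points of $Q$ farther than $C_0h$ from $\partial Q$. On each simplex, the elements of $V$ are polynomials of degree $\le p$.

Lagrange elements on quasi-uniform meshes, curved only at boundaries and interfaces, have both properties.

**Theorem 2.** *Assume (H1), (H2) and (S). There are $c,C>0$ such that for every $k\ge C$ there is a source $f\neq0$, independent of $h$ and of the mesh, with the following properties. It is $k$-oscillatory, that is, $\|f\|_{p-1,\mathcal Q}\le C\|f\|_{\mathcal H^*}$. If $V$ satisfies (M1) and (M2) with $kh\le c$, then every Galerkin approximation $u_V$ of $u=\mathcal Rf$ satisfies*
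$$\begin{aligned}\|u-u_V\|_0&\ge c\min\{1,\ \rho(kh)^{2p}\}\,\|u\|_1,\\ \|u-u_V\|_1&\ge c\min\{1,\ (kh)^p+\rho(kh)^{2p}\}\,\|u\|_1,\\ \|u-u_V\|_1&\ge c\min\{(kh)^{-p},\ 1+\rho(kh)^p\}\operatorname{dist}(u,V).\end{aligned}$$

Thus both bounds in (1.1) are attained at every large wavenumber, with no assumption on the growth of $\rho$. The worst relative error for $k$-oscillatory data tends to zero **if and only if** $\rho(kh)^{2p}\to0$. When $kh\to0$, the method is uniformly quasi-optimal **if and only if** $\rho(kh)^p$ is bounded.

### 2.3 Arbitrary meshes and arbitrary bases

Now assume only (H1) and (H2). Lemma 5.1 fixes a constant $\Lambda=\Lambda(\Omega,M)$. Call $F\in L^2(\mathbb R^d)$ *band-limited* if $\hat F$ is supported in $\{|\xi|\le\Lambda k\}$. We write $\mathcal RF$ for $\mathcal R(F|_\Omega)$, and similarly for $\mathcal R^*$. Define
$$\mathcal E(V)=\sup\Big\{\frac{\|u-u_V\|_0}{\|u\|_1+\|F\|_0}\ :\ F\ne0\text{ band-limited},\ u=\mathcal RF\Big\},$$
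with $\mathcal E(V)=\infty$ if the Galerkin matrix is singular. This is a weak measure of error: it is at most the worst relative error over band-limited sources, in either $\|\cdot\|_0$ or $\|\cdot\|_1$.

Below, $c_0,c_1>0$ depend only on $\Omega$, $B$ and $M$.

**Theorem 3.** *Let $B$ be covered by finitely many convex cells $K$ with disjoint interiors, of arbitrary shapes and sizes. Suppose that the elements of $V$ are polynomials of degree $\le p_K$ on $K\cap B$, where $1\le p_K\le p$. Put $N=\sum_Kp_K^d$. If $\mathcal E(V)\le\tau$ with $k^{-1}\le\tau\le c_0$, then*
$$p>c_1\log(k/\tau)\qquad\text{or}\qquad N\ge c_1k^d\,(k/\tau)^{d/(2p)} .$$
*In particular, $N\le\nu k^d$ with $\nu\ge2$ forces $p\ge c\log k/\log\nu$.*

For Lagrange elements on shape-regular meshes, $N$ is comparable to the number of unknowns in these cells. For smooth nontrapping problems and fixed $p$, uniform meshes attain the bound, by (1.1). So grading and anisotropy cannot improve the worst-case rate. The last assertion is the converse of the Melenk–Sauter theorem.

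Finally, we allow arbitrary basis functions. Put $\lambda_k=\log k/\log\log k$.

**Theorem 4.** *(a) Let $k$ be large and $\ell\ge1$. Suppose that $V$ is spanned by $N$ functions whose supports have diameter at most $\ell/k$. If $\mathcal E(V)\le c_0$, then*
$$N\ge c_1\,k^d\,\ell^{-d}\lambda_k^{d-1}.$$

*(b) Consider the impedance problem on a smooth domain $\Omega$, with $\mathcal H=H^1(\Omega)$ and $a(u,v)=a_0(u,v)-ik^{-1}\int_{\partial\Omega}u\bar v$. For every $\tau>0$ there is $C_\tau$ such that, whenever $k\ge C_\tau$ and $2\le\ell\le\lambda_k^{(d-1)/d}$, there is a space $V$ spanned by $N$ functions with supports of diameter at most $\ell/k$, for which*
$$\mathcal E(V)\le\tau,\qquad N\le C_\tau k^d\ell^{-d}\lambda_k^{d-1}.$$
*The Galerkin method in $V$ is quasi-optimal uniformly in $k$.*

This answers the question of [BS], whether pollution is avoidable, for conforming Galerkin methods. With $O(k^d)$ unknowns, the basis functions must extend over at least a constant times $(\log k/\log\log k)^{(d-1)/d}$ wavelengths, and this order is optimal.

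**Scope.** The results concern Galerkin methods with the standard form and equal trial and test spaces. They make no claim about Petrov–Galerkin or dispersion-corrected schemes. Theorem 1 holds for each solution, whereas Theorems 2–4 are worst-case statements. As in (1.1), the source in Theorem 2 is not required to vanish in the PML.

**Method.** The phase error of a Galerkin method has a sign. Like a Rayleigh–Ritz eigenvalue error [BO], it is essentially the square of a best approximation error, so contributions from different elements cannot cancel. This positivity replaces Fourier analysis of the stencil.

## 3. A lower bound for approximation

The following estimate is of the type proved in [LXX, Ga].

**Lemma 3.1.** *Let $W$ be a finite union of $(h,\sigma)$-simplices with disjoint interiors. On each simplex, let $w$ be $H^{p+2}$ and let $v$ be a polynomial of degree $\le p$. Then, with constants depending only on $p$ and $\sigma$,*
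$$|w-v|_{1,W}\ge c(kh)^p\big(|w|_{p+1,W}-Ckh\,|w|_{p+2,W}\big).$$

*Proof.* On a simplex $K$, the Bramble–Hilbert lemma gives $q\in\mathbb P_{p+1}$ with $|w-q|_{j,K}\le C(kh)^{p+2-j}|w|_{p+2,K}$ for $j\le p+1$. By the inverse inequality,
$$|q|_{p+1,K}=|q-v|_{p+1,K}\le C(kh)^{-p}|q-v|_{1,K}.$$
Hence $|w|_{p+1,K}\le C(kh)^{-p}|w-v|_{1,K}+Ckh|w|_{p+2,K}$. Square and sum over $K$. ∎

## 4. Proof of Theorem 1

Put $e=u-u_h$, $\varepsilon=(kh)^p$ and $n=p(p+3)+1$. We may assume $\|u\|_{1,D'}>0$.

**Step 1: a scale on which $u$ has bounded growth.** Let $r_0=\frac12\min\{1,\operatorname{dist}(D',\partial D)\}$. Let $D_t$ be the open $t$-neighbourhood of $D'$, with $D_0=D'$, and put $m(t)=\|u\|_{1,D_t}$.

Choose $t\in[0,r_0)$ at which $(r_0-t)^nm(t)$ is at least half its supremum. With $r=(r_0-t)/2\le 1$, this gives
$$m(t+r)\le2^{n+1}m(t),\qquad m(t)\ge cr^{-n}m(0).\tag{4.1}$$
Normalise so that $m(t)=1$, and set
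$$U_s=D_{t+sr},\qquad R=kr,\qquad\gamma=\min\{1,R\},\qquad E=\|e\|_{1,U_1}.$$
Thus $\|u\|_{1,U_0}=1$ and $\|u\|_{1,U_1}\le C$.

**Step 2: best approximation.** We claim that
$$\|u-v_h\|_{1,U_{1/4}}\ge c\gamma^n\varepsilon\qquad\text{for all }v_h\in X.\tag{4.2}$$
Interior elliptic estimates on balls of radius $\gamma/(2k)\le r/2$ give $|u|_{p+2,U_{1/4}}\le C\gamma^{-p-2}$.

For a lower bound on $|u|_{p+1}$, take $\psi\in C_c^\infty(U_{1/8};[0,1])$ with $\psi=1$ on $U_0$ and $|\nabla\psi|\le C/r$. Write $\mu_j=|u|_{j,U_{1/8}}$, so that $\mu_0,\mu_1\le C$. The identity $a_0(u,\psi u)=0$ gives
$$\Big|\int\psi\,(k^{-2}|\nabla u|^2-|u|^2)\Big|\le CR^{-1}\mu_0\mu_1 .$$
Therefore
$$1\le\int\psi\,(k^{-2}|\nabla u|^2+|u|^2)\le2\min\{\mu_0,\mu_1\}^2+CR^{-1}\mu_0\mu_1\le C\gamma^{-1}\min\{\mu_0,\mu_1\}.$$
Since $u=-k^{-2}\Delta u$, we have $\mu_j\le C\mu_{j+2}$. Hence $\mu_{p+1}\ge c\gamma$, whatever the parity of $p$.

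Apply the Freudenthal subdivision to split each simplex into $J^d$ simplices, where $J=\lceil\gamma^{-p-3}\rceil$. These are $(h',\sigma')$-simplices, with $h'=Ch/J$ and with $C,\sigma'$ depending only on $\sigma$. For small $kh$ we have $h'<r/8$, so those meeting $U_{1/8}$ lie in $U_{1/4}$. Lemma 3.1 on their union gives
$$|u-v_h|_{1,U_{1/4}}\ge c\,(kh\gamma^{p+3})^p\,(c\gamma-Ckh\,\gamma).$$
This proves (4.2).

If $R\le1$, then (4.1) and (4.2) give $E\ge c(kr)^n\varepsilon\ge ck^n\varepsilon\,m(0)$, which implies the theorem.

From now on let $R\ge1$. Then $E\ge c\varepsilon\ge c\varepsilon\,m(0)$ by (4.2). Since $m(0)\le Cr$ by (4.1), it remains to prove
$$E\ge c\min\{1,R\varepsilon^2\}.\tag{4.3}$$
We may assume $E\le1$.

**Step 3: the localised error has small energy.** Take $\chi\in C_c^\infty(U_{1/2};[0,1])$ with $\chi=1$ on $U_{1/4}$ and $|\partial^\alpha\chi|\le C_\alpha r^{-|\alpha|}$. Then $|(k^{-1}\partial)^\alpha\chi|\le C_\alpha R^{-1}$ for $\alpha\ne0$. Since $h\le(kh)r$, the union $W$ of the mesh simplices meeting $\operatorname{supp}\chi$ lies in $U_{3/4}$. Put $y=\chi e\in H^1(\mathbb R^d)$, so that $\|y\|_1\le CE$.

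Let $I_h$ be the Lagrange interpolant. The derivatives of order $p+1$ of $v_h\in X$ vanish on each simplex $K$. The interpolation estimate, Leibniz's rule and the inverse inequality give the superapproximation bound (cf. [NS])
$$\|\chi v_h-I_h(\chi v_h)\|_{1,K}\le C\varepsilon|\chi v_h|_{p+1,K}\le C\varepsilon R^{-1}\|v_h\|_{p,K}\le CR^{-1}\|v_h\|_{0,K}.\tag{4.4}$$
The function $I_h(\chi v_h)$ is supported in $W\subset D$, so $a_0(e,I_h(\chi v_h))=0$. Also,
$$a_0(\chi e,v_h)-a_0(e,\chi v_h)=k^{-2}\int\nabla\chi\cdot(e\nabla\bar v_h-\bar v_h\nabla e).$$
Combining these three facts,
$$|a_0(y,v_h)|\le CR^{-1}E\,\|v_h\|_{1,W}\qquad(v_h\in X).\tag{4.5}$$
Now write
$$a_0(y,y)=(y,P(\chi u))-a_0\big(y,I_h(\chi u_h)\big)-a_0\big(y,\chi u_h-I_h(\chi u_h)\big).$$
We have $\|P(\chi u)\|_0\le CR^{-1}$ and $\|u_h\|_{1,W}\le C$. By (4.4) and (4.5),
$$|a_0(y,y)|\le CR^{-1}E.\tag{4.6}$$

**Step 4: low frequencies cannot cancel high frequencies.** Split $y=y_L+y_H$, where $\hat y_L=1_{|\xi|\le2k}\,\hat y$. Any $\phi$ with spectrum in $\{|\xi|\le2k\}$ satisfies
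$$\|\phi\|_1\le C\|\phi\|_0,\qquad\|\phi-I_h\phi\|_{1,D}\le C\varepsilon\|\phi\|_0.\tag{4.7}$$
Take $\phi=Py_L$. Let $\tilde\chi\in C_c^\infty(U_{3/4};[0,1])$ equal $1$ on $U_{1/2}$, with $|\nabla\tilde\chi|\le C/r$. Put $\zeta=\tilde\chi(\phi-I_h\phi)$, so that $\|\zeta\|_1\le C\varepsilon\|\phi\|_0$. By Plancherel's theorem, and since $y$ is supported in $U_{1/2}$,
$$\|\phi\|_0^2=a_0(y,\phi)=a_0(y,I_h\phi)+(\phi,\zeta)+a_0(y_H,\zeta).$$
Apply (4.5) to the first term, and absorb the second using the smallness of $\varepsilon$. This gives
$$\|\phi\|_0\le CR^{-1}E+C\varepsilon\|y_H\|_1.$$
For $|\xi|\ge2k$ we have $k^{-2}|\xi|^2-1\ge\frac35(k^{-2}|\xi|^2+1)$. Using (4.6) and $\|y_L\|_0\le E\le1$, we obtain
$$\tfrac35\|y_H\|_1^2\le a_0(y_H,y_H)=a_0(y,y)-(\phi,y_L)\le CR^{-1}E+C\varepsilon E\|y_H\|_1 .$$
Hence
$$\|y_H\|_1^2\le CR^{-1}E+C\varepsilon^2E^2.\tag{4.8}$$

On $U_{1/4}$ we have $u-(u_h+I_hy_L)=y_H+(y_L-I_hy_L)$. By (4.2) and (4.7), $c\varepsilon\le\|y_H\|_1+C\varepsilon E$. With (4.8), this yields
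$$\varepsilon^2\le CR^{-1}E+C\varepsilon^2E^2 .$$
One of the two terms on the right is at least $\varepsilon^2/2$, which proves (4.3). ∎

**Proof of the corollary.** It suffices to show that $\|u\|_{1,D'}\ge c$. Let $\psi$ be smooth, equal to $0$ near $\{|x|\le R_1\}$ and to $1$ near $\{|x|\ge R_2\}$. Then $v=\psi u-e_\theta$ is outgoing on $\mathbb R^d$, and $Pv=[P,\psi]u$ is supported in $D'$. The free resolvent bound (see e.g. [Sp]) gives
$$\|v\|_{0,\{|x|<R_2\}}\le Ck\|Pv\|_0\le C\|u\|_{1,D'}.$$
Since $|v|=1$ on $\{|x|<R_1\}$, the claim follows. ∎

## 5. A duality identity

Assume (H1) and (H2). As in [GS1, CS], which build on the elliptic projection of [FW], we make $a$ coercive by adding a smoothing term. Let $\Pi$ be the Fourier multiplier with symbol $1_{|\xi|\le\Lambda k}$. Extending functions by zero outside $\Omega$, put
$$Sv=\sqrt M\,\Pi v\in L^2(\mathbb R^d),\qquad b(u,v)=a(u,v)+(Su,Sv).$$

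**Lemma 5.1.** *For a suitable $\Lambda=\Lambda(\Omega,M)\ge2$, we have $\operatorname{Re}b(v,v)\ge(2M)^{-1}\|v\|_1^2$ for all $v\in\mathcal H$.*

*Proof.* Extension by zero is bounded from $H^{1/4}(\Omega)$ to $H^{1/4}(\mathbb R^d)$ [Mc, Chapter 3]. By interpolation, $\|v\|_{H^{1/4}(\Omega)}\le Ck^{1/4}\|v\|_1$. Thus $\|(1-\Pi)v\|_0\le C\Lambda^{-1/4}\|v\|_1$, and
$$\|Sv\|_0^2\ge M\|v\|_0^2-CM\Lambda^{-1/2}\|v\|_1^2 .$$
Take $\Lambda$ large and use (H1). ∎

**Lemma 5.2.** *Let $w=\mathcal R^*g$. Let $z$ be the unique element of $w+V$ with $b(v,z)=0$ for all $v\in V$. Then*
$$\operatorname{dist}(w,V)\le\|z\|_1\le C\operatorname{dist}(w,V),\qquad|b(w,z)|\ge c\|z\|_1^2.\tag{5.1}$$
*If $u_V$ is a Galerkin approximation of $u\in\mathcal H$ and $e=u-u_V$, then*
$$b(u,z)=(e,g)+(Se,Sz),\qquad\text{so}\qquad|b(u,z)|\le\|e\|_0\big(\|g\|_0+\sqrt M\|Sz\|_0\big).\tag{5.2}$$

*Proof.* The bounds (5.1) follow from Céa's lemma and from $b(w,z)=b(z,z)$. Since $u_V\in V$, we have $b(u,z)=b(e,z)$. Since $z-w\in V$, we have $a(e,z)=a(e,w)=(e,g)$. ∎

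In [GS1, CS] this kind of identity is used to bound $(e,g)$ from above. We use it to bound $e$ from below.

**Lemma 5.3.** *(i) For each $z\in\mathcal H$ there is a band-limited $F$ such that $u^z=\mathcal RF$ satisfies*
$$b(u^z,z)=\|Sz\|_0^2,\qquad\|u^z\|_1+\|F\|_0\le C\|Sz\|_0 .$$

*(ii) For each $g_0\in L^2(\Omega)$ we have $\mathcal R^*g_0=w^++\mathcal R^*G$, where $G$ is band-limited and $\|w^+\|_1+\|G\|_0\le C\|g_0\|_0$.*

*Proof.* Both parts use the Lax–Milgram lemma for $b$. For (i), solve $b(u^z,v)=(Sz,Sv)$ for all $v\in\mathcal H$, and take $F=\sqrt M\,S(z-u^z)$. For (ii), solve $b(v,w^+)=(v,g_0)$ for all $v\in\mathcal H$, and take $G=\sqrt M\,Sw^+$. ∎

Finally, fix $\psi\in C_c^\infty(2B)$ with $\psi=1$ on $B$. Put $w_\theta=\psi e_\theta$ and $g_\theta=Pw_\theta$. By (H2),
$$w_\theta=\mathcal Rg_\theta=\mathcal R^*g_\theta,\qquad\|g_\theta\|_0\le C/k.\tag{5.3}$$
In particular, $\rho\ge ck$.

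## 6. Proof of Theorem 2

Again put $\varepsilon=(kh)^p$. Elliptic regularity [Mc, Theorems 4.18 and 4.20], (H1) and induction on $m$ give
$$\|v\|_{m+2,\mathcal Q}\le C_m\big(\|v\|_0+\|f\|_{m,\mathcal Q}\big)\qquad\text{if }v=\mathcal Rf\text{ or }v=\mathcal R^*f.\tag{6.1}$$
Band-limited functions satisfy $\|F\|_m\le C_m\|F\|_0$.

**Step 1: a smooth, nearly extremal adjoint solution.** Choose $g_0$ with $\|g_0\|_0=1$ and $\|\mathcal R^*g_0\|_0\ge\rho/2$. Since $\rho\ge ck$, the function $G$ of Lemma 5.3(ii) satisfies $\|\mathcal R^*G\|_0\ge\rho/4$ for large $k$. Normalising and using (6.1), we obtain $w=\mathcal R^*g$ with
$$\|w\|_0=1,\qquad\|g\|_0\le C/\rho,\qquad\|w\|_{p+2,\mathcal Q}\le C.\tag{6.2}$$

**Step 2: $\operatorname{dist}(w,V)\asymp\varepsilon$.** The upper bound follows from (M1).

On each $Q$ we have $\bar\mu w=-k^{-2}\nabla\cdot(\bar A\nabla w)-g$. With (6.2), this gives $1\le C\sum_Q|w|_{2,Q}+C/k$. So for large $k$ there is a $Q$ with $\|w\|_{H^2(Q)}\ge ck^2$, in the unweighted norm. The interpolation inequality
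$$\|w\|_{H^2(Q)}\le C\|w\|_{L^2(Q)}^{1-2/(p+1)}\|w\|_{H^{p+1}(Q)}^{2/(p+1)}$$
then gives $\|w\|_{H^{p+1}(Q)}\ge ck^{p+1}$. Derivatives of order at most $p$ contribute $O(k^p)$, so $|w|_{p+1,Q}\ge c$ for large $k$.

Let $\Sigma$ be the part of $Q$ within distance $C_0h$ of $\partial Q$. The multiplicative trace inequality on surfaces parallel to $\partial Q$ gives
$$\|v\|_{0,\Sigma}^2\le Ch\|v\|_{L^2(Q)}\|v\|_{H^1(Q)}\le Ckh\|v\|_{1,Q}^2 .$$
Hence $|w|_{p+1,\Sigma}\le C(kh)^{1/2}$. For small $kh$, (M2) and Lemma 3.1 now give $\operatorname{dist}(w,V)\ge c\varepsilon$.

**Step 3: $Sz$ is of second order.** Let $z$ be as in Lemma 5.2, so that $\|z\|_1\asymp\varepsilon$. By Lemma 5.3(i) and (6.1), $\|u^z\|_{p+1,\mathcal Q}\le C\|Sz\|_0$. Since $b(\cdot,z)$ vanishes on $V$,
$$\|Sz\|_0^2=b(u^z,z)\le C\operatorname{dist}(u^z,V)\|z\|_1\le C\varepsilon^2\|Sz\|_0 .$$
Thus $\|Sz\|_0\le C\varepsilon^2$.

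**Step 4: the solution.** Fix $\varphi\in C_c^\infty(B)$ with $\|\varphi\|_0=1$, and put $u=w+\delta\varphi$. The term $\delta\varphi$ serves only to make the source $k$-oscillatory.

By (M1), $\operatorname{dist}(\varphi,V)\le C\varepsilon$, so $|b(\varphi,z)|\le C\varepsilon^2$. By (5.1), we can fix a small $\delta>0$, independent of $k$ and $V$, such that
$$\|u\|_1\asymp1,\qquad\operatorname{dist}(u,V)\asymp\varepsilon,\qquad|b(u,z)|\ge c\varepsilon^2 .$$
Then (5.2) gives
$$\|u-u_V\|_0\ge\frac{c\,\varepsilon^2}{\rho^{-1}+\varepsilon^2}\ge c\min\{1,\rho\varepsilon^2\}.$$
This is the first bound of the theorem. The second follows by combining it with $\|u-u_V\|_1\ge\operatorname{dist}(u,V)\ge c\varepsilon$. The third follows from the second and $\operatorname{dist}(u,V)\le C\varepsilon$.

**Step 5: the source.** Define $f=-k^{-2}\nabla\cdot(A\nabla u)-\mu u$ on each $Q$. The function $w$ satisfies the conormal conditions for $\bar A$ on the interfaces and the Neumann boundary. Since $A$ is real there, $u$ satisfies those for $A$. Hence $u=\mathcal Rf$.

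By (6.2), $\|f\|_{p-1,\mathcal Q}\le C$. By (H2),
$$(f,\varphi)=a_0(u,\varphi)=(g,\varphi)+\delta a_0(\varphi,\varphi)=-\delta+O(k^{-1}).$$
So $\|f\|_{\mathcal H^*}\ge c$ for large $k$, and $f$ is $k$-oscillatory. ∎

## 7. Proofs of Theorems 3 and 4(a)

The next proposition makes no assumption on the structure of $V$. It says that a Galerkin method of modest accuracy must approximate every plane wave very well.

**Proposition 7.1.** *Assume (H1) and (H2). There are $c_0,C>0$ such that, if $\mathcal E(V)\le\tau$ and $k^{-1}\le\tau\le c_0$, then*
$$\min_{v\in V}\|e_\theta-v\|_{1,B}^2\le C\tau/k\qquad\text{for every }\theta\in S^{d-1}.$$

*Proof.* Let $z$ be as in Lemma 5.2 for $w=w_\theta$. By Lemma 5.3(i) and the definition of $\mathcal E(V)$, the Galerkin error $e$ for $u^z$ satisfies $\|e\|_0\le C\tau\|Sz\|_0$. By (5.2) and (5.3),
$$\|Sz\|_0^2=b(u^z,z)\le C\tau\|Sz\|_0\big(k^{-1}+\|Sz\|_0\big).$$
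For small $c_0$ this gives $\|Sz\|_0\le C\tau/k$. By (5.1) and (5.3),
$$c\|z\|_1^2\le|b(w_\theta,z)|=|(g_\theta,z)+(Sw_\theta,Sz)|\le Ck^{-1}\|z\|_1+C\tau/k .$$
Hence $\operatorname{dist}(w_\theta,V)^2\le\|z\|_1^2\le C(k^{-2}+\tau/k)\le C\tau/k$. Finally, $w_\theta=e_\theta$ on $B$. ∎

**Proof of Theorem 3.** Replace each $K$ by the closure of $K\cap B$, which is convex, and discard cells of measure zero.

Fix a cell $K$, of diameter $h_K$. Choose $x_0\in K$ and a unit vector $\omega$ with $x_0+h_K\omega\in K$. Put
$$m=p_K,\qquad s=\min\{h_K/(2m),\,1/k\},\qquad t_K=ks/5\le1/5 .$$
The set $K'=(K+x_0)/2$ has measure $2^{-d}|K|$. By convexity, $K'+js\omega\subset K$ for $0\le j\le m$.

For $v\in V$, the polynomial $q=(ik)^{-1}\theta\cdot\nabla v$ has degree at most $m-1$ on $K$, and $\|e_\theta-q\|_{0,K}\le|e_\theta-v|_{1,K}$. The $m$-th difference with step $s\omega$ annihilates $q$ and multiplies $e_\theta$ by $(e^{iks\theta\cdot\omega}-1)^m$. Its norm from $L^2(K)$ to $L^2(K')$ is at most $2^m$. Therefore
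$$|e_\theta-v|_{1,K}^2\ge2^{-d}|K|\,\big|\sin(ks\,\theta\cdot\omega/2)\big|^{2m}.$$
At least half of all directions satisfy $|\theta\cdot\omega|\ge\frac12$. For these, the right-hand side is at least $2^{-d}|K|\,t_K^{2p}$. Sum over $K$, apply Proposition 7.1 and average over $\theta$ to get
$$\sum_K|K|\,t_K^{2p}\le C\tau/k .$$

By Markov's inequality, there is $C'\ge1$, independent of $p$, such that the cells with $t_K^{2p}\le C'\tau/k$ fill at least half of $B$. Suppose that $p\le c_1\log(k/\tau)$. If $c_1$ is small enough, these cells satisfy
$$t_K\le\sqrt{C'}\,(\tau/k)^{1/(2p)}\le\sqrt{C'}e^{-1/(2c_1)}<1/5 .$$
For them, $t_K=kh_K/(10p_K)$, and so $p_K\ge ckh_K(k/\tau)^{1/(2p)}$. Raise this to the power $d$, use $h_K^d\ge|K|$, and sum over these cells. ∎

**Lemma 7.2.** *Let $m\ge2$, and let $W\subset L^2(B(0,1))$ be a subspace with $\dim W\le m^{d-1}$. Then*
$$\int_{S^{d-1}}\min_{v\in W}\|e^{i\theta\cdot x}-v\|_{L^2(B(0,1))}^2\,d\theta\ge m^{-Cm}.$$

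*Proof.* Let $T\phi(x)=\int_{S^{d-1}}e^{i\theta\cdot x}\phi(\theta)\,d\theta$. For a spherical harmonic $Y$ of degree $l$, the Funk–Hecke formula gives
$$TY(x)=(2\pi)^{d/2}i^l|x|^{1-d/2}J_{l+d/2-1}(|x|)\,Y(x/|x|).$$
So $T$ maps an orthonormal basis of spherical harmonics to an orthogonal family in $L^2(B(0,1))$. The alternating series for $J_\kappa$ gives $J_\kappa(t)\ge\frac34(t/2)^\kappa/\Gamma(\kappa+1)$ for $0\le t\le1$ and $\kappa\ge0$. Hence $\|T\phi\|\ge m^{-Cm}\|\phi\|$ on the span of the harmonics of degree at most $m$.

This span has dimension greater than $m^{d-1}$, so it contains a unit vector $\phi$ with $T\phi\perp W$. Let $\pi_W$ be the orthogonal projection onto $W$. Then
$$\|T\phi\|=\|(1-\pi_W)T\phi\|\le\int_{S^{d-1}}\|(1-\pi_W)e^{i\theta\cdot x}\|\,|\phi(\theta)|\,d\theta .$$
The Cauchy–Schwarz inequality finishes the proof. ∎

**Proof of Theorem 4(a).** For large $k$, $B$ contains at least $ck^d$ disjoint balls of radius $1/k$. Each support meets at most $(\ell+2)^d$ of them. So on at least half of these balls, the restriction of $V$ has dimension at most $n_0=CN\ell^dk^{-d}$.

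Put $m=\lfloor n_0^{1/(d-1)}\rfloor+2$. Apply Lemma 7.2, translated and rescaled, on each of these balls; translation only multiplies $e_\theta$ by a unimodular constant. Summing, and using Proposition 7.1 with $\tau=c_0$, gives
$$ck^d\cdot k^{-d}m^{-Cm}\le C/k .$$
Thus $m\log m\ge c\log k$, and so $m\ge c\lambda_k$. For large $k$ it follows that $n_0\ge c\lambda_k^{d-1}$. ∎

## 8. Proof of Theorem 4(b)

Put $\eta=\sup_{\|g_0\|_0=1}\operatorname{dist}(\mathcal R^*g_0,V)$. By Schatz's argument [Sc], any Galerkin error $e=u-u_V$ satisfies
$$\|e\|_0\le M\eta\|e\|_1,\qquad M^{-1}\|e\|_1^2\le M\|e\|_1\operatorname{dist}(u,V)+M\|e\|_0^2 .$$
If $\eta$ is small, the method is therefore well posed and quasi-optimal, and $\mathcal E(V)\le C\eta$. We construct $V$ with $\eta$ as small as we please, by a multilevel version of the partition of unity method [MB].

For the impedance problem, $\rho\le Ck$ [BSW]. The estimate (6.1) also holds, by regularity for the Neumann problem with boundary data $\pm ikv$. So for $\|g_0\|_0=1$, Lemma 5.3(ii) gives
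$$\mathcal R^*g_0=w^++w,\qquad\|w^+\|_2\le C,\qquad\|w\|_s\le C_sk\ \text{ for all }s,\qquad Pw=G\ \text{ in }\Omega,\tag{8.1}$$
where $G$ is band-limited and $\|G\|_0\le C$. Extend $w^+$ and $w$ to $\mathbb R^d$ by Stein's extension operator, which preserves these bounds.

Now dilate by $k$, and renormalise so that $\|g_0\|_0=1$. Then $P=-\Delta-1$, the norms are the usual Sobolev norms, $\Omega$ has diameter $O(k)$, and (8.1) is unchanged. We use three local facts.

**Polynomial approximation.** For $R\ge1$ and integers $J,s\ge1$, the standard $p$-version estimate and scaling give
$$\min_{q\in\mathbb P_J}\|v-q\|_{1,B(0,R)}\le C_sR^sJ^{1-s}\|v\|_{s,B(0,R)}.\tag{8.2}$$

**Homogeneous solutions.** Let $\mathcal W_m$ be the space of Taylor polynomials of degree $m$ at $0$ of local solutions of $Pv=0$ (a quasi-Trefftz space). The equation determines all their coefficients from those with $\alpha_1\le1$, so $\dim\mathcal W_m\le Cm^{d-1}$.

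Suppose that $m\ge2$, $1\le R\le m$ and $Pv=0$ in $B(0,3m)$. Then the Taylor polynomial $q\in\mathcal W_m$ of $v$ satisfies
$$\|v-q\|_{1,B(0,R)}\le(C_1R/m)^m\|v\|_{0,B(0,3m)}.\tag{8.3}$$
To see this, note that derivatives of solutions are solutions. Iterating the interior gradient estimate on unit balls bounds all derivatives of order at most $m+1$ on $B(0,R)$ by $C^{m+2}\|v\|_{0,B(0,3m)}$. Taylor's theorem and $m!\ge(m/e)^m$ give (8.3).

**Particular solutions.** For $j\in\mathbb Z^d$ define $v_j$ by
$$v_j(j+y)=(2\pi)^{-d/2}\int\hat G(\xi)\,e^{i\xi\cdot j}\,\Phi(\xi,y)\,d\xi,\qquad\Phi(\xi,y)=\frac{e^{i\xi\cdot y}-e^{i\xi\cdot y/|\xi|}}{|\xi|^2-1}.$$
Since $P_y\Phi=e^{i\xi\cdot y}$, we have $Pv_j=G$ on $\mathbb R^d$. Since $|\xi-\xi/|\xi||=||\xi|-1|$, we have $|\partial_y^\alpha\Phi|\le C_\alpha(1+|y|)$ for $|\xi|\le\Lambda$.

For fixed $y$, the numbers $\partial^\alpha v_j(j+y)$ are therefore the lattice values of a band-limited function of $L^2$ norm at most $C_\alpha(1+|y|)$. By Sobolev embedding on unit cubes, their $\ell^2$ norm obeys the same bound. Integrating in $y$ gives
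$$\sum_{j\in\mathbb Z^d}\|v_j\|_{s,B(j,R)}^2\le C_sR^{d+2}\qquad(R\ge1).\tag{8.4}$$

**The space.** Fix $\varphi\in C_c^\infty(B(0,1))$ whose integer translates sum to $1$; this is possible because $\sqrt d/2<1$. For $j\in2^l\mathbb Z^d$ put $\varphi_{l,j}(x)=\varphi(2^{-l}(x-j))$.

Define $L\ge0$ by $2^{L+1}\le\ell<2^{L+2}$. Let $n>\max\{2C_1,4d\}$ be an integer, to be chosen depending on $\tau$, and put $m=\lceil n\lambda_k\rceil$. Let $V$ be spanned by the restrictions to $\Omega$ of four families:

1. $\varphi_{0,j}\,\mathbb P_n$;
2. $\varphi_{l,j}\,\varphi_{l+1,j'}\,\mathcal W_{n2^l}(\cdot-j)$, for $0\le l<L$;
3. $\varphi_{L,j}\,\mathcal W_m(\cdot-j)$, for those $j$ with $B(j,3m)\subset\Omega$;
4. $\varphi_{L,j}\,\mathbb P_J$ with $J=\lceil k^{1/(2d)}\rceil$, for the remaining $j$.

All supports have diameter at most $\ell$, which is $\ell/k$ in the original variables. Counting the four families, and using $\ell^d\le\lambda_k^{d-1}$,
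$$N\le Cn^dk^d+C\sum_{l\ge0}\Big(\frac k{2^l}\Big)^d(n2^l)^{d-1}+C\Big(\frac k\ell\Big)^dm^{d-1}+Cmk^{d-1/2}\le C_nk^d\ell^{-d}\lambda_k^{d-1}.$$

**Approximation.** Telescoping the functions $\sum_j\varphi_{l,j}v_j$ over $l$ gives
$$w^++w=\sum_j\varphi_{0,j}(w^++v_j)+\sum_{l<L}\sum_{j,j'}\varphi_{l,j}\varphi_{l+1,j'}(v_{j'}-v_j)+\sum_j\varphi_{L,j}(w-v_j).$$
We approximate each bracket in its local space. On each level, the cutoffs have bounded overlap and bounded $C^1$ norms. So the $H^1$ error on that level is at most $C$ times the $\ell^2$ norm of the local errors.

*Family 1.* By (8.1), (8.2) and (8.4) with $s=2$, the error is at most $C/n$.

*Family 2.* Each $v_{j'}-v_j$ solves the homogeneous equation on $\mathbb R^d$, and only pairs with $|j-j'|\le3\cdot2^l$ occur. By (8.3) and (8.4), the total error is at most
$$C\sum_{l\ge0}(C_1/n)^{n2^l}(n2^l)^{d/2+1}\le C/n .$$

*Family 3.* Here $P(w-v_j)=0$ in $B(j,3m)$. Since $2^L\le m^{1-1/d}$, for large $k$ we have
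$$(C_12^L/m)^m\le m^{-m/(2d)}\le k^{-n/(4d)} .$$
By (8.1), (8.3) and (8.4), the error is at most $Ck^{-n/(4d)}m^{d/2}(k+m)$. This tends to $0$ as $k\to\infty$, because $n>4d$.

*Family 4.* By (8.1), (8.2) and (8.4), the error is at most $C_s\ell^{s+d/2}(k+\ell)\,k^{(1-s)/(2d)}$. For $s=2d+2$ this tends to $0$.

Hence $\eta\le C/n+o(1)$ as $k\to\infty$, uniformly in $\ell$, with $C$ independent of $n$. Choosing first $n$ and then $k$ large completes the proof. ∎
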